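\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sy}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[The anisotropic $p$-Calder\'on problem]{Determination of H\"older continuous metrics in the anisotropic $p$-Calder\'on problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the determination of the matrix-valued coefficient $A$ in
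\[
\Div\big((A\nabla u\cdot\nabla u)^{(p-2)/2}A\nabla u\big)=0\quad\text{in }\Omega\subset\R^n
\]
by the Dirichlet to Neumann (DN) map $\Lambda_A$. Let $n\ge3$, $1<p<\infty$, $p\neq2$ and $\alpha>2/3$. We prove that two coefficients which are close to the identity in $C^{0,\alpha}$ and have the same DN map differ by a diffeomorphism fixing the boundary. The determination is H\"older stable, which is impossible for $p=2$. The proof probes the medium with the critical point of a homogeneous $p$-harmonic function. It uses neither unique continuation nor a uniqueness theorem for the linear problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with the recovery of the symmetric positive definite matrix $A$ in the \emph{anisotropic $p$-Laplace equation}
\begin{equation}\label{eq:PDE}
\begin{cases}
\Div\big((A\nabla u\cdot\nabla u)^{(p-2)/2}A\nabla u\big)=0&\text{in }\Omega,\\
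u=f&\text{on }\partial\Omega.
\end{cases}
\end{equation}
The data are encoded in the \emph{Dirichlet to Neumann (DN) map}
\[
\Lambda_Af=(A\nabla u\cdot\nabla u)^{(p-2)/2}A\nabla u\cdot\nu\big|_{\partial\Omega},
\]
where $\nu$ is the outer unit normal. Our standing assumptions are that $\Omega\subset\R^n$ is a bounded domain with smooth boundary and that
\begin{equation}\label{eq:standing}
n\ge3,\qquad 1<p<\infty,\qquad p\ne2,\qquad 2/3<\alpha<1.
\end{equation}
For $A=(\det g)^{1/p}g^{-1}$, equation \eqref{eq:PDE} is the $p$-Laplace equation of the Riemannian metric $g$. The DN map determines the energy
\[
E_A(f)=\langle\Lambda_Af,f\rangle=\min_{u|_{\partial\Omega}=f}\int_\Omega(A\nabla u\cdot\nabla u)^{p/2}\,dx.
\]
If $\Phi$ is a $C^1$ diffeomorphism of $\overline\Omega$ fixing every boundary point, then
\[
\Phi_*A=\big(|\det D\Phi|^{-2/p}\,D\Phi\,A\,D\Phi^T\big)\circ\Phi^{-1}
\]
has the same DN map as $A$. The anisotropic $p$-Calder\'on problem asks whether this is the only obstruction to uniqueness.

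\subsection{Main results and relation to earlier work}

We measure the distance between two DN maps by
\[
\dist(\Lambda_{A_1},\Lambda_{A_2})=\sup_f\frac{|\langle\Lambda_{A_1}f-\Lambda_{A_2}f,f\rangle|}{E_I(f)},
\]
where $I$ is the identity matrix and $f\in W^{1-1/p,p}(\partial\Omega)$ is nonconstant.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:standing}. There are $\eps_0,\vartheta,C>0$, depending only on $n,p,\alpha,\Omega$, with the following property. If $A_1,A_2$ are symmetric and $\|A_j-I\|_{C^{0,\alpha}(\overline\Omega)}\le\eps_0$ for $j=1,2$, then there is a $C^{1,\alpha}$ diffeomorphism $\Phi$ of $\overline\Omega$ with $\Phi|_{\partial\Omega}=\mathrm{id}$ and
\[
\|A_2-\Phi_*A_1\|_{L^\infty(\Omega)}\le C\dist(\Lambda_{A_1},\Lambda_{A_2})^{\vartheta}.
\]
In particular, $\Lambda_{A_1}=\Lambda_{A_2}$ if and only if $A_2=\Phi_*A_1$ for such a diffeomorphism.
\end{theorem}

Both coefficients are unknown, and they are not assumed to agree on $\partial\Omega$. The matrix $(\det g)^{1/p}g^{-1}$ determines $g$ if $p\ne n$ and its conformal class if $p=n$. Hence we obtain the following geometric statement.

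\begin{corollary}
Assume \eqref{eq:standing}. Let $g_1,g_2$ be metrics on $\overline\Omega$, sufficiently close to the Euclidean one in $C^{0,\alpha}$, whose $p$-Laplacians have the same DN map. Then there is a boundary-fixing $C^{1,\alpha}$ diffeomorphism $(\overline\Omega,g_1)\to(\overline\Omega,g_2)$ which is an isometry if $p\ne n$ and conformal if $p=n$.
\end{corollary}

For $p\neq2$, most earlier work concerns scalar coefficients $A=\gamma^{2/p}I$. Salo and Zhong \cite{SZ} determined $\gamma$ on the boundary, and Guo, Kar and Salo \cite{GKS} proved interior results for ordered weights. C\^arstea and Feizmohammadi \cite{CF} linearized at solutions without critical points and obtained uniqueness for smooth weights in the plane. For $n\ge3$, Lin and Lin \cite{LL} proved rigidity of the constant weight. Qiu, Xu, Zhao and Zhou \cite{QXZZ} proved global uniqueness for $C^\infty$ weights, and they report an independent proof by Colbrook. The anisotropic problem was solved for smooth metrics on surfaces by C\^arstea, Kar and Mishra \cite{CKM}. We know of no earlier uniqueness theorem for \eqref{eq:PDE} with $p\ne2$, $n\ge3$ and general matrix coefficients.

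Theorem \ref{thm:main} also goes beyond the linear theory in two respects. The first is regularity. For $p=2$ and $n\ge3$, the anisotropic problem was treated for analytic metrics by Lee and Uhlmann \cite{LU} and was recently solved for $C^\infty$ metrics in \cite{OAI}. Rigidity theorems near Euclidean and conformally Euclidean metrics are proved in \cite{Lin,MS}. Below Lipschitz regularity unique continuation fails, and this leads to counterexamples with H\"older metrics and partial data \cite{DKN}. The second is stability. For $p=2$ no H\"older estimate holds, even for scalar coefficients close to a constant in $C^m$ \cite{Man}.

Our result is local. We do not treat coefficients of arbitrary size, nor exponents $\alpha\le2/3$.

Let us describe the method. We use a $p$-harmonic function $P$ which is homogeneous of degree $1+\kappa$ and has an isolated critical point at the origin. At $A=I$ and $f=P(\cdot-x)$, the derivative of $E_A(f)$ in the direction $H$ is a multiple of
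\begin{equation}\label{eq:riesz}
\int H(y):\big(|\nabla P|^{p-2}\nabla P\otimes\nabla P\big)(y-x)\,dy.
\end{equation}
For $p=2$ this is a polynomial in $x$. For $p\ne2$ we show that \eqref{eq:riesz} and its rotated versions form a system of Riesz potentials of order $\sigma=n+p\kappa$ which is elliptic modulo changes of variables. Differences of high order in $x$, with step $r$, therefore isolate the part of $H$ which oscillates at scale $r$.

The main work is to retain this property when $I$ is replaced by a rough coefficient. We measure $H=A_2-A_1$ by its norm $\delta$ in a H\"older space of order $-2/3$. Roughly speaking, $H$ displaces the critical point by at most $\delta$, so scales well above $\delta$ can be probed. The remaining scales are controlled by the H\"older bound on $H$. For equal DN maps the two estimates combine to give $\delta\le\delta/2$.

\subsection{Organization of the article}

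Section \ref{sec:notation} fixes the notation, and Section \ref{sec:forward} contains the facts on \eqref{eq:PDE} that we need. In Section \ref{sec:P} we construct $P$ and prove the ellipticity of \eqref{eq:riesz}. Section \ref{sec:linear} provides weighted estimates for the linearization at $P$. These are applied to rough coefficients in Section \ref{sec:asymptotics}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Notation}\label{sec:notation}

\begin{itemize}
\item Constants implied by $\lesssim$ depend only on $n,p,\alpha,\Omega$ and on choices made in terms of these. We write $B_\rho=\{|y|<\rho\}$ and $B=B_1$.

\item $\Sy$ is the space of real symmetric $n\times n$ matrices, and $H:K=\tr(HK)$. We put
\[
J(A,\xi)=(A\xi\cdot\xi)^{\frac{p-2}2}A\xi,\qquad T(A,\xi)=(A\xi\cdot\xi)^{\frac{p-2}2}\xi\otimes\xi,
\]
with value zero at $\xi=0$. For $\xi\ne0$ the Jacobian $J_\xi$ is symmetric and positive definite.

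\item $(\Pi_j)_{j\ge0}$ is a Littlewood--Paley decomposition, where the symbol of $\Pi_j$, $j\ge1$, is supported in $2^{j-1}\le|\omega|\le2^{j+1}$. We fix $a=2/3$ and set
\[
\|H\|_{-a}=\sup_{j\ge0}2^{-ja}\|\Pi_jH\|_{L^\infty},\qquad |K|_\alpha=\sup_{h\neq0}\frac{\|K(\cdot+h)-K\|_{L^1}}{|h|^\alpha}.
\]
Splitting the decomposition at frequency $1/\rho$, where $0<\rho\le1$, gives
\begin{align}
\Big|\int H:K\Big|&\lesssim\|H\|_{-a}\big(\rho^{-a}\|K\|_{L^1}+\rho^{\alpha-a}|K|_\alpha\big),\label{eq:pair}\\
\|H\|_{L^\infty}&\lesssim\rho^{-a}\|H\|_{-a}+\rho^\alpha\|H\|_{C^{0,\alpha}}.\label{eq:interp}
\end{align}

\item $D_\rho=\{\rho/2\le|y|\le2\rho\}$. When we work on $\overline B$, we intersect $D_\rho$ with $\overline B$ and take $\rho\le1$. We put $\|g\|_\rho=\sup_{D_\rho}|g|+\rho^\alpha[g]_{C^{0,\alpha}(D_\rho)}$. If $K\in C^{0,\alpha}(\R^n)$ is supported in $D_\rho$ and $\rho\le1$, then \eqref{eq:pair} yields
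\begin{equation}\label{eq:pair2}
\Big|\int H:K\Big|\lesssim\|H\|_{-a}\,\rho^{n-a}\|K\|_\rho.
\end{equation}

\item A continuous vector field $F$ on an annular region centered at $0$ is \emph{balanced} if $\Div F=0$ and its flux through the spheres centered at $0$ vanishes. Let $\chi$ be a radial cutoff whose gradient is supported in $D_\rho$ and is $O(1/\rho)$. If $F$ is balanced, then $\nabla\chi\cdot F$ has mean zero. Bogovski\u\i's operator \cite[Section III.3]{Gal} and Morrey's inequality give a $C^{0,\alpha}$ field $Y$ supported in $D_\rho$ such that
\begin{equation}\label{eq:bog}
\chi F-Y\text{ is balanced},\qquad\|Y\|_\rho\lesssim\sup_{D_\rho}|F|.
\end{equation}
\end{itemize}

\section{The anisotropic $p$-Laplace equation}\label{sec:forward}

\subsection{Well-posedness and regularity}

By strict convexity, \eqref{eq:PDE} has a unique solution $u\in W^{1,p}(\Omega)$, which minimizes the energy. The DN map is defined by $\langle\Lambda_Af,g\rangle=\int_\Omega J(A,\nabla u)\cdot\nabla g$ for $g\in W^{1,p}(\Omega)$. We use the following known results for uniformly positive $A\in C^{0,\alpha}$. Their constants depend on $A$ only through its ellipticity and its H\"older norm.

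\begin{enumerate}[(R1)]
\item\label{R1} For some $\alpha_0>0$, the $C^{0,\alpha_0}$ norm of $\nabla u$ on compact subsets is bounded in terms of $\|\nabla u\|_{L^p}$ \cite{Mf}. If $f\in C^{1,\alpha}$, then the $C^{1,\alpha_0}$ norm of $u$ up to the boundary is bounded in terms of $\|f\|_{C^{1,\alpha}}$ \cite{Lie}. By uniqueness, $u\in C^1(\overline\Omega)$ thus depends continuously on $(A,f)\in C^{0,\alpha}\times C^{1,\alpha}$.
\item\label{R2} Where $|\nabla u|$ lies between two positive constants, the equation is uniformly elliptic. There $u$ obeys local $C^{1,\alpha}$ bounds, up to the boundary if $f\in C^{1,\alpha}$ \cite{GG}.
\item\label{R3} For a solution in $B_2$, the field $V=|\nabla u|^{(p-2)/2}\nabla u$ satisfies $\|V(\cdot+h)-V\|_{L^2(B_1)}\le C|h|^\alpha\|V\|_{L^2(B_2)}$ for $|h|\le1/2$ \cite{DE}.
\end{enumerate}

Let $u_s$ be the solution with coefficient $A+sH$ and boundary value $f$. Using $u_s$ as a competitor for nearby values of $s$, and the continuity in \ref{R1}, we find
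\begin{equation}\label{eq:envelope}
E_{A+H}(f)-E_A(f)=\frac p2\int_0^1\!\!\int H:T(A+sH,\nabla u_s)\,dy\,ds.
\end{equation}

\subsection{Fixing the gauge}

We use $p$-harmonic coordinates, whose local theory for H\"older metrics is developed in \cite{JLS}. Harmonic coordinates play the same role for $p=2$ in \cite{SU,Lin}.

\begin{lemma}\label{lem:coord}
Let $\eps=\|A-I\|_{C^{0,\alpha}(\overline\Omega)}$ be small. There is a boundary-fixing $C^{1,\alpha}$ diffeomorphism $\Phi$ of $\overline\Omega$ such that $\|\Phi_*A-I\|_{C^{0,\alpha}}\lesssim\eps$ and $\Div J(\Phi_*A,e_i)=0$ in $\Omega$ for $1\le i\le n$.
\end{lemma}

\begin{proof}
The linearization of $w\mapsto\Div J(I,e_i+\nabla w)$ at zero is $\Delta+(p-2)\partial_i^2$. The implicit function theorem and \cite[Theorem 8.34]{GT} give solutions $x_i+w_i$ of \eqref{eq:PDE} with $w_i|_{\partial\Omega}=0$ and $\|w_i\|_{C^{1,\alpha}}\lesssim\eps$. Extended by zero, $w=(w_i)$ has small Lipschitz constant on $\R^n$. So $\Phi=\mathrm{id}+w$ is a diffeomorphism of $\overline\Omega$. It transforms these solutions into the coordinate functions.
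\end{proof}

The derivative of $A\mapsto J(A,e_i)$ at $I$ is $\Gamma_iH=He_i+\frac{p-2}2H_{ii}e_i$. For $|\omega|=1$, the symbols of infinitesimal changes of variables form the space
\[
\cG_\omega=\{H_X:X\in\R^n\},\qquad H_X=\omega\otimes X+X\otimes\omega-\tfrac2p(\omega\cdot X)I.
\]

\begin{lemma}\label{lem:algebra}
Let $|\omega|=1$ and $H\in\Sy$.
\begin{enumerate}[(i)]
\item If $H\in\cG_\omega$ and $\omega\cdot\Gamma_iH=0$ for all $i$, then $H=0$.
\item $H\in\cG_\omega$ if and only if $H\omega\cdot\omega+(p-1)H\theta\cdot\theta=0$ for all unit vectors $\theta\perp\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
One computes $\omega\cdot\Gamma_iH_X=(1+(p-2)\omega_i^2)X_i$. This proves (i) and shows that $\dim\cG_\omega=n$. Each $H_X$ satisfies the condition in (ii). A matrix satisfying that condition is determined by $H\omega$, so such matrices form a space of dimension at most $n$.
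\end{proof}

\section{A homogeneous $p$-harmonic function}\label{sec:P}

\subsection{Construction}

Homogeneous $p$-harmonic functions go back to Krol' \cite{Kr}. Entire ones with an isolated critical point are constructed in \cite{KS,PT}. We include a construction because we need to know the signs of the derivatives. Let $\theta\in[0,\pi]$ be the angle between $y$ and $e_n$.

\begin{lemma}\label{lem:P}
There are $\kappa>0$ and a $p$-harmonic function $P\in C^1(\R^n)\cap C^\infty(\R^n\setminus0)$, homogeneous of degree $1+\kappa$ and invariant under $O(n-1)\times O(1)$, such that $-\partial_iP/y_i$ for $i<n$ and $\partial_nP/y_n$ extend to smooth positive functions on $\R^n\setminus0$.
\end{lemma}

\begin{proof}
For $\kappa\ge0$ consider the problem
\begin{equation}\label{eq:ODE}
D\psi'=(p-1)\kappa-(n-2)\frac{\cos\varphi\,\sin\psi}{\sin\theta},\qquad\psi(0)=0,
\end{equation}
where $\varphi=\theta+\psi$ and $D=\cos^2\varphi+(p-1)\sin^2\varphi$. Near the origin it reads $\theta\psi'=(p-1)\kappa\theta-(n-2)\psi+\dots$. Since $2-n$ is not a positive integer, the Briot--Bouquet theorem gives a unique analytic solution, which depends continuously on $\kappa$. It is odd and extends to $[0,\pi)$.

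For $\kappa=0$ we have $\psi=0$. For $\kappa>0$ we have $\psi'(0)=(p-1)\kappa/(n-1)>0$, and $\psi'>0$ wherever $\psi\in\{0,\pi/2\}$. Moreover, $\psi'\to\infty$ uniformly on $[\pi/4,\pi/2]$ as $\kappa\to\infty$. Hence we can fix $\kappa>0$ with $\psi(\pi/2)=\pi/2$. Then $0<\psi<\pi/2$ on $(0,\pi/2)$, and $\psi(\pi-\theta)=\pi-\psi(\theta)$ by uniqueness.

Put $k=1+\kappa$, $d=n-2+(p-2)\kappa$ and
\[
Z=\big(d\cos\varphi-(n-2)\cot\theta\sin\varphi\big)/D.
\]
Then \eqref{eq:ODE} is the first of the equations
\begin{equation}\label{eq:polar}
\varphi'=k+Z\cos\varphi,\qquad b'/b=Z\sin\varphi.
\end{equation}
We define $b>0$ by the second equation and $b(0)=1$. This function is even about $0$ and about $\pi/2$. Set $P=k^{-1}|y|^kb\cos\varphi$. By \eqref{eq:polar},
\begin{gather}
\nabla P=|y|^\kappa b\,(\cos\varphi\,e_r-\sin\varphi\,e_\theta),\notag\\
\big(b^{p-1}\sin^{n-2}\theta\,\sin\varphi\big)'=(d+k)\,b^{p-1}\sin^{n-2}\theta\,\cos\varphi.\label{eq:stream}
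\end{gather}
As $d+k=n-1+(p-1)\kappa$, identity \eqref{eq:stream} says that $\Div J(I,\nabla P)=0$ away from the origin. The flux is continuous, so this holds weakly in $\R^n$. Finally,
\[
-\frac{\partial_iP}{y_i}=|y|^{\kappa-1}b\,\frac{\sin\psi}{\sin\theta}\quad(i<n),\qquad\frac{\partial_nP}{y_n}=|y|^{\kappa-1}b\,\frac{\cos\psi}{\cos\theta}.
\]
These are smooth and positive because $\psi'(0)>0$ and $\psi'(\pi/2)>0$.
\end{proof}

From now on $P$ is fixed, and we set
\[
\sigma=n+p\kappa=d+2k>3.
\]

\subsection{Ellipticity}

The next lemma is the only place where $p\ne2$ is used.

\begin{lemma}\label{lem:nonpoly}
The function $|\nabla P|^p$ is not a polynomial.
\end{lemma}

\begin{proof}
Otherwise $b^p$ is a positive trigonometric polynomial, and $g=b'/b$ is meromorphic in $\theta$. At a point of $(0,\pi/2)$ where $\varphi=\pi/2$, we have $g\ne0$ by \eqref{eq:polar}. So $b^p$ is not constant and has a nonreal zero $\theta_0$. This is a simple pole of $g$. By \eqref{eq:polar}, the function $v=\tan\varphi$ satisfies
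\[
\Big(p-1+\frac{(n-2)\cot\theta}{g}\Big)v^2-\frac dg\,v+1=0,\qquad v'=(1+v^2)\Big(k+\frac gv\Big).
\]
The first equation continues $v$ analytically along a path to $\theta_0$, and the second persists under this continuation. At $\theta_0$ the function $v$ has a convergent Puiseux series whose constant term satisfies $v_0^2=-1/(p-1)$. Thus $(\theta-\theta_0)v'\to0$. By the second equation, the same limit equals $(1+v_0^2)v_0^{-1}\operatorname{Res}_{\theta_0}g$. This is nonzero, since $1+v_0^2=(p-2)/(p-1)$.
\end{proof}

For $R\in O(n)$ let $T_R=T(I,\nabla(P\circ R^{-1}))$. It is even and homogeneous of degree $p\kappa$. Away from the origin its Fourier transform $\widehat T_R$ is real, smooth and homogeneous of degree $-\sigma$, and $\widehat T_R(\omega)=R\,\widehat T_I(R^{-1}\omega)R^T$.

\begin{proposition}\label{prop:elliptic}
Let $|\omega|=1$ and $H\in\Sy$. If $H:\widehat T_R(\omega)=0$ for all $R\in O(n)$, then $H\in\cG_\omega$.
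\end{proposition}

\begin{proof}
The $p$-Laplace equation implies $\Div(T_R-p^{-1}(\tr T_R)I)=0$. So the span $\mathcal V$ of the matrices $\widehat T_R(\omega)$ lies in
\[
\cG_\omega^\perp=\{K\in\Sy:K\omega=p^{-1}(\tr K)\omega\}.
\]
We must prove equality. Restriction to $\omega^\perp$ identifies $\cG_\omega^\perp$ with the symmetric forms on $\omega^\perp$. Under the stabilizer of $\omega$ these split into two inequivalent irreducible parts, the traceless forms and the scalar ones. The space $\mathcal V$ is invariant. If it is a proper subspace, it therefore lies in one of the two parts.

In the traceless case, $\tr\widehat T_I=0$ on $\R^n\setminus0$. In the scalar case, we have for all $\omega\ne0$
\[
\widehat T_I(\omega)=a_1I+a_2\,\omega\otimes\omega,\qquad(p-1)|\omega|^2a_2=(n-p)a_1,
\]
where $a_1,a_2$ are smooth and $O(n-1)$ invariant. Since $n\ge3$, the symmetry of $P$ gives $y_1(T_I)_{22}=y_2(T_I)_{12}$. Hence $\partial_1(\widehat T_I)_{22}=\partial_2(\widehat T_I)_{12}$, which reduces to $\partial_1a_1=\omega_1a_2$. This means that $|\omega|^{-(n-p)/(p-1)}a_1$ has vanishing $\omega_1$-derivative. That function is homogeneous of negative degree, so it is zero. Thus $\widehat T_I=0$ on $\R^n\setminus0$.

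In both cases the Fourier transform of $\tr T_I=|\nabla P|^p$ is supported at the origin. This contradicts Lemma \ref{lem:nonpoly}.
\end{proof}

\section{Linearization at the homogeneous solution}\label{sec:linear}

Let $\cA=J_\xi(I,\nabla P)$. This matrix is smooth and positive definite away from the origin, and homogeneous of degree $(p-2)\kappa$. We measure functions $w$ and fluxes $G$ relative to $P$ by
\[
[w]_\rho=\rho^{-\kappa}\|\nabla w\|_\rho,\qquad\langle G\rangle_\rho=\rho^{-(p-1)\kappa}\|G\|_\rho,\qquad[w]^*_\rho=\rho^{-\kappa-n}\sup_Y\Big|\int\nabla w\cdot Y\Big|.
\]
Here $Y$ runs over the $C^{0,\alpha}$ fields, on $\R^n$ or on $\overline B$, which are supported in $D_\rho$ and satisfy $\|Y\|_\rho\le1$.

Suppose that $\Div(\cB\nabla w-G)=0$ on $\{\rho/4<|y|<4\rho\}$, where $\rho^{-(p-2)\kappa}\cB$ is uniformly elliptic and bounded in the scaled H\"older norm. When we work on $B$, suppose also that $w=0$ on $\partial B$. The local Schauder estimates \cite[Section 8.11]{GT}, with the usual interpolation and absorption of the lower order term, give
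\begin{equation}\label{eq:schauder}
[w]_\rho\lesssim\sup_{\rho/2\le\rho'\le2\rho}\big([w]^*_{\rho'}+\langle G\rangle_{\rho'}\big).
\end{equation}

\subsection{A right inverse}

\begin{lemma}\label{lem:kondratiev}
For every $m$ outside a discrete set $\mathcal D\subset\R$ there is a linear map $G\mapsto w$ such that $\Div(\cA\nabla w-G)=0$ in $\R^n\setminus0$ and
\[
\sup_{\rho>0}\rho^m[w]_\rho\le C_m\sup_{\rho>0}\rho^m\langle G\rangle_\rho.
\]
\end{lemma}

\begin{proof}
With $t=\log|y|$, the operator $|y|^{2-(p-2)\kappa}\Div(\cA\nabla\,\cdot)$ is a smooth, translation invariant elliptic operator on $\R\times S^{n-1}$. Such an operator is an isomorphism $e^{\lambda t}C^{2,\alpha}\to e^{\lambda t}C^{0,\alpha}$ for all real $\lambda$ outside a discrete set \cite{Ko,MP}. Given $G$, solve the equation with zero boundary values on each dyadic annulus, and glue the solutions by a dyadic partition of unity. The error consists of commutator terms of class $C^{0,\alpha}$. We remove it by the isomorphism with $\lambda=1+\kappa-m$.
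\end{proof}

We now fix the exponents. Since $\alpha>2/3$, there is $\gamma\in(1/3,\alpha-1/3)$ with $-\gamma,1-\gamma\notin\mathcal D$. We choose $m_->1$ so close to $1$ that
\begin{equation}\label{eq:exponents}
m_--a\le\gamma\le\alpha+a-m_-,\qquad m_-\le2-\gamma,\qquad m_-<\sigma/2,
\end{equation}
and we put $m_+=\sigma-m_-$.

\subsection{A Liouville theorem}

\begin{lemma}\label{lem:liouville}
If $\cA\nabla v$ is balanced on $\R^n\setminus0$ and $|\nabla v|\le C|y|^\kappa\max(|y|^{-m_-},|y|^{-m_+})$, then $v$ is constant.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\mathcal C$ be a half-space or a planar quadrant. Let $\mathcal M$ be a homogeneous matrix field which is symmetric and positive definite in $\mathcal C$ and vanishes continuously on $\partial\mathcal C\setminus0$. Define $\beta$ by $\int_{\mathcal C\cap D_\rho}|\mathcal M|=C\rho^{\beta+2}$. Suppose that $h$ is smooth on $\overline{\mathcal C}\setminus0$, solves $\Div(\mathcal M\nabla h)=0$, tends to zero at infinity, and is $O(|y|^{-l})$ at the origin with $0<l<\beta$. We claim that $h=0$.

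Fix $c>0$ and $s\in(1,2)$ with $sl<\beta$, and put $g=1+(h-c)_+$. Let $\chi$ vanish on $B_\rho$ and equal $1$ outside $B_{2\rho}$. Testing with $\chi^2(g^{s-1}-1)$ gives
\[
\int\chi^2g^{s-2}\mathcal M\nabla g\cdot\nabla g\le C\int g^s|\mathcal M||\nabla\chi|^2\le C\rho^{\beta-sl}.
\]
Letting $\rho\to0$, we see that $g$ is constant, so $h\le c$. The same applies to $-h$, and the claim follows.

\textbf{Step 2.} Let $e$ be a unit vector with $e=e_n$ or $e\perp e_n$. Let $v_e$ be the odd part of $v$ under reflection in $e^\perp$. Both $v_e$ and $\partial_eP$ solve $\Div(\cA\nabla\,\cdot)=0$. By Lemma \ref{lem:P}, the quotient $h=v_e/\partial_eP$ is smooth away from $0$, and $|h|\le C\max(|y|^{1-m_-},|y|^{1-m_+})$. On $\{y\cdot e>0\}$ it solves the equation of Step 1 with $\mathcal M=(\partial_eP)^2\cA$. Here $\beta=\sigma-2>m_+-1$, so $v_e=0$. These reflections generate $O(n-1)\times O(1)$. Hence $v$ is invariant under this group.

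\textbf{Step 3.} On the quadrant with coordinates $t=|y|\sin\theta>0$ and $y_n>0$, consider the stream function
\[
Q_v=|y|^{n-1}\int_0^\theta(\cA\nabla v\cdot e_r)\sin^{n-2}\theta'\,d\theta'.
\]
Let $\cA_2$ be the restriction of $\cA$ to the meridian plane. Then $\nabla Q_v$ is the rotation of $t^{n-2}\cA_2\nabla v$ by a right angle. Therefore $\Div(\mathcal N\nabla Q_v)=0$ with $\mathcal N=t^{2-n}\cA_2/\det\cA_2$, which is homogeneous of degree $-d$. We have $Q_v=O(\theta^{n-1})$ at the axis. Also $Q_v=0$ at $\theta=\pi/2$, since $v$ is even in $y_n$ and its flux vanishes.

As $\cA\nabla P=(p-1)J(I,\nabla P)$, the same construction applies to $P$. By \eqref{eq:stream}, $Q_P$ is a positive multiple of $|y|^{d+k}b^{p-1}\sin^{n-2}\theta\sin\varphi$. It is positive in the quadrant and vanishes exactly to orders $n-1$ and $1$ on the two sides. Thus $h=Q_v/Q_P$ is smooth up to the sides. By interior estimates for $v$, it satisfies $|h|\le C\max(|y|^{-m_-},|y|^{-m_+})$. Step 1 with $\mathcal M=Q_P^2\mathcal N$ and $\beta=\sigma$ gives $Q_v=0$. Hence $\nabla v=0$.
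\end{proof}

\subsection{Weighted estimates}

Let $\mathcal H$ be the Hilbert space of all $w\in H^1_{\rm loc}(\overline B\setminus0)$ with $w|_{\partial B}=0$ and $\int_B\cA\nabla w\cdot\nabla w<\infty$. We consider symmetric matrix fields $\cB$ with
\begin{equation}\label{eq:close}
\|\cB-\cA\|_\rho\le c_0\rho^{(p-2)\kappa},
\end{equation}
where $c_0>0$ is a sufficiently small constant.

\begin{proposition}\label{prop:weighted}
Let \eqref{eq:close} hold for $0<\rho\le1$, and let $G\in C^{0,\alpha}(\overline B)$ vanish near $0$. There is a unique $w=\mathcal SG\in\mathcal H$ such that $\int(\cB\nabla w-G)\cdot\nabla\phi=0$ for all $\phi\in\mathcal H$. For $m_-\le m\le m_+$ it satisfies
\[
\sup_{0<\rho\le1}\rho^m[w]_\rho\lesssim\sup_{0<\rho\le1}\rho^m\langle G\rangle_\rho.
\]
\end{proposition}

\begin{proof}
Call a weight $\mu>0$ \emph{admissible} if $\rho^{m_-}\mu(\rho)$ is nonincreasing and $\rho^{m_+}\mu(\rho)$ is nondecreasing. We first show that, uniformly in admissible $\mu$,
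\begin{equation}\label{eq:apriori}
\sup_\rho\frac{[w]_\rho}{\mu(\rho)}\lesssim\sup_\rho\frac{\langle G\rangle_\rho}{\mu(\rho)}
\end{equation}
whenever $\cA\nabla w-G$ is balanced and the left side is finite. Here $G$ need not vanish near $0$. We use the blow-up method of Simon \cite{Si}.

\textbf{Step 1.} Suppose that \eqref{eq:apriori} fails on $\R^n\setminus0$. Then there is a sequence for which the left side is $1$ and the right side tends to $0$. By \eqref{eq:schauder} there are points $y_l$ with $|\nabla w_l(y_l)|\gtrsim\rho_l^\kappa\mu_l(\rho_l)$, where $\rho_l=|y_l|$. A subsequence of
\[
\frac{w_l(\rho_l\,\cdot)-w_l(y_l)}{\rho_l^{1+\kappa}\mu_l(\rho_l)}
\]
converges in $C^1_{\rm loc}(\R^n\setminus0)$. The limit is nonconstant and satisfies the hypotheses of Lemma \ref{lem:liouville}, which is impossible.

\textbf{Step 2.} Now let $w$ be defined on $\overline B\setminus0$ and vanish on $\partial B$. We cut it off in $D_1$ and use \eqref{eq:bog} and Step 1. This gives \eqref{eq:apriori} with the additional term $[w]_1/\mu(1)$ on the right.

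If that term could not be dropped, then \eqref{eq:schauder} and compactness would produce $w\neq0$, vanishing on $\partial B$, with $\cA\nabla w$ balanced and $[w]_\rho\le\rho^{-m_+}$. Apply the estimate just obtained to this $w$ with $\mu=\rho^{-m_-}+t\rho^{-m_+}$, and let $t\to0$. We find $[w]_\rho\lesssim\rho^{-m_-}$. Now integrate by parts on $B\setminus B_\rho$. As the flux vanishes, we may subtract a constant from $w$ in the boundary term. Hence
\[
\int_{B\setminus B_\rho}\cA\nabla w\cdot\nabla w\lesssim\rho^{\sigma-2m_-}\to0.
\]
So $w=0$, a contradiction.

\textbf{Step 3.} The Lax--Milgram theorem gives $w=\mathcal SG$. The field $\cB\nabla w-G$ is balanced, since $\phi$ may be constant near $0$. Finite energy and \eqref{eq:schauder} imply $[w]_\rho=O(\rho^{-\sigma/2})$. Thus \eqref{eq:apriori} applies with $\mu=\rho^{-m}+t\rho^{-m_+}$ and source $G-(\cB-\cA)\nabla w$. We absorb the last term using \eqref{eq:close} and let $t\to0$.
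\end{proof}

Our solutions will satisfy linear equations only outside a small ball. Fix a smooth radial function $\chi$ which vanishes on $B_1$ and equals $1$ outside $B_2$, and put $\chi_r=\chi(\cdot/r)$.

\begin{lemma}\label{lem:cut}
Let $r\le1/8$, and let \eqref{eq:close} hold for $r\le\rho\le1$. Let $\mathcal S$ be the solution operator for $\cA+\chi_{r/2}(\cB-\cA)$. Suppose that $w\in C^{1,\alpha}$ and $G\in C^{0,\alpha}$ on $\{r/2\le|y|\le1\}$, that $w|_{\partial B}=0$, and that $\cB\nabla w-G$ is balanced. Then
\[
w=\mathcal S(\chi_rG)+w'\quad\text{for }|y|\ge2r,\qquad[w']_\rho\lesssim([w]_r+\langle G\rangle_r)(r/\rho)^{m_+}.
\]
\end{lemma}

\begin{proof}
After decreasing $c_0$, Proposition \ref{prop:weighted} applies to the modified matrix, which equals $\cB$ for $|y|\ge r$. Let $c$ be the mean of $w$ on $D_r$, and let $Y$ be given by \eqref{eq:bog} for $F=\cB\nabla w-G$. Then
\[
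c+\chi_r(w-c)=\mathcal S\big(\chi_rG+Y+(w-c)\cB\nabla\chi_r\big).
\]
The last two sources are supported in $D_r$. We apply Proposition \ref{prop:weighted} to them with $m=m_+$.
\end{proof}

\section{Asymptotic behavior of solutions near a moving critical point}\label{sec:asymptotics}

Throughout this section, $A_0$ and $H$ are $\Sy$-valued functions on $\overline B$ with $\supp H\subset B_{1/2}$ and
\begin{equation}\label{eq:hyp}
A_0(0)=I,\qquad\|A_0-I\|_{C^{0,\alpha}}+\|H\|_{C^{0,\alpha}}\le\eps,\qquad\delta:=\|H\|_{-a}\le\eps r^{\alpha+a}.
\end{equation}
Here $\eps$ is small and $0<r\le r_*$, with a constant $r_*$ fixed below. The symbol $o(1)$ denotes quantities which tend to zero with $\eps$, uniformly in $A_0$, $H$ and $r$. We put $A_s=A_0+sH$ for $0\le s\le1$, and $P_z=P(\cdot+z)$. By \eqref{eq:interp}, $\|H\|_{L^\infty}\lesssim\eps r^\alpha$. Hence
\begin{equation}\label{eq:As}
\|H\|_\rho+\|A_s-I\|_\rho+\sup_{B_\rho}|A_s-I|\lesssim\eps\rho^\alpha\qquad(r\le\rho\le1).
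\end{equation}

\subsection{Approximate solutions}

\begin{lemma}\label{lem:approx}
There are a scalar function $v_0$ and an $\R^n$-valued function $v_1$ on $\overline B\setminus0$, with $[v_0]_\rho\lesssim\eps\rho^\gamma$ and $[v_1]_\rho\lesssim\eps\rho^{\gamma-1}$, such that
\[
U_z=P_z+v_0+z\cdot v_1
\]
has the following properties. The function $U_0$ solves $\Div J(A_0,\nabla U_0)=0$ in $B$. Moreover, $J(A_0,\nabla U_z)-R_z$ is balanced for a field $R_z$ with
\[
\langle R_z\rangle_\rho\lesssim\eps\rho^\gamma(|z|/\rho)^2\qquad(8|z|\le\rho\le1).
\]
\end{lemma}

\begin{proof}
The equation for $v_0$ is $\Div(\cA\nabla v_0-G(v_0))=0$, where
\[
G(v)=J(I,\nabla P)+\cA\nabla v-J(A_0,\nabla P+\nabla v).
\]
We have $\langle G(0)\rangle_\rho\lesssim\eps\rho^\alpha$. On the set where $[v]_\rho\le C\eps\rho^\gamma$ for all $\rho$, we also have $\langle G(v)-G(\tilde v)\rangle_\rho\lesssim\eps[v-\tilde v]_\rho$. Extend fields beyond $\partial B$ by a fixed linear extension operator. Lemma \ref{lem:kondratiev} with $m=-\gamma$ and the contraction principle then give $v_0$. The flux of $U_0$ is continuous at the origin, so $U_0$ is a weak solution in $B$.

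Next, $\|J_\xi(A_0,\nabla U_0)-\cA\|_\rho\lesssim\eps\rho^{(p-2)\kappa+\gamma}$ and $\Div(\cA\nabla\partial_iP)=0$. The same argument with $m=1-\gamma$ gives the components of $v_1$ as solutions of
\[
\Div\big(J_\xi(A_0,\nabla U_0)\nabla(\partial_iP+v_{1,i})\big)=0.
\]
The flux of this field through $\partial B_\rho$ is constant and $O(\rho^{n-2+(p-1)\kappa})$, so it vanishes. The same is true for $\cA\nabla\partial_iP$.

Put $F(z)=J(A_0,\nabla U_z)-J(I,\nabla P_z)$. We have shown that $F(0)$ and $\partial_zF(0)$ are balanced. For $8|z|\le\rho$, the bounds on $v_0$, $v_1$ and $A_0-I$ give $\langle\partial_z^2F(z)\rangle_\rho\lesssim\eps\rho^{\gamma-2}$. We take $R_z=F(z)-F(0)-z\cdot\partial_zF(0)$.
\end{proof}

\subsection{Comparison with the exact solutions}

Let $u_{s,z}$ solve
\[
\Div J(A_s,\nabla u_{s,z})=0\ \text{ in }B,\qquad u_{s,z}=U_z\ \text{ on }\partial B.
\]
The boundary value does not depend on $s$.

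\begin{proposition}\label{prop:compare}
There are $c_1,r_*>0$ such that, for small $\eps$, $0\le s\le1$ and $|z|\le c_1r$, the function $e=u_{s,z}-U_z$ satisfies
\begin{gather}
[e]_\rho\lesssim\eps\rho^\gamma,\qquad[e]^*_\rho\lesssim\eps r^\gamma(r/\rho)^{m_-}\qquad(r\le\rho\le1),\label{eq:e}\\
\sup_{B_{8r}}|\nabla u_{s,z}-\nabla P_z|\le o(1)\,r^\kappa.\label{eq:core}
\end{gather}
\end{proposition}

\begin{proof}
Let $\Theta(s,z)$ be the supremum of $|y|^{-\kappa}|\nabla e|$ over $r/16\le|y|\le1$. It is continuous by \ref{R1}, and $\Theta(0,0)=0$. The estimates \eqref{eq:e} and \eqref{eq:core} imply $\Theta\le c_1/2$ for small $\eps$. By connectedness it is therefore enough to prove them under the assumption $\Theta\le c_1$.

\textbf{Step 1: the linear equation.} Put
\[
\cB=\int_0^1J_\xi(A_s,\nabla U_z+t\nabla e)\,dt,\qquad G_H=J(A_0,\nabla U_z)-J(A_s,\nabla U_z).
\]
Then $\cB\nabla e-G_H+R_z$ is balanced on $\{|y|\ge r/16\}$. On this set $|\nabla u_{s,z}|$ is comparable to $|y|^\kappa$. By \ref{R2} and scaling, $[u_{s,z}]_\rho\lesssim1$ for $\rho\ge r/4$. So \eqref{eq:schauder} applies and gives $[e]_\rho\lesssim c_1+\eps$ for $\rho\ge r$. We choose $c_1$ so small that \eqref{eq:close} holds for these $\rho$.

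Let $X=[e]_r+\eps r^\gamma$. By Lemma \ref{lem:cut} and \eqref{eq:As}, we have for $|y|\ge2r$
\[
e=\mathcal S(\chi_rG_H)-\mathcal S(\chi_rR_z)+e',\qquad[e']_\rho\lesssim X(r/\rho)^{m_+}.
\]
Since $m_-\le2-\gamma$, Proposition \ref{prop:weighted} gives $[\mathcal S(\chi_rR_z)]_\rho\lesssim\eps r^\gamma(r/\rho)^{m_-}$.

\textbf{Step 2: the contribution of $H$.} We argue by duality. Let $Y$ be as in the definition of $[\cdot]^*_\rho$, and let $\zeta=\mathcal SY$. By Proposition \ref{prop:weighted},
\[
[\zeta]_{\rho'}\lesssim\rho^{-(p-1)\kappa}\min\{(\rho/\rho')^{m_-},(\rho/\rho')^{m_+}\}.
\]
The symmetry of $\cB$ and the fundamental theorem of calculus in the variable $A$ give
\[
\int\nabla\mathcal S(\chi_rG_H)\cdot Y=\int\chi_rG_H\cdot\nabla\zeta=\int H:K,\qquad\|K\|_{\rho'}\lesssim(\rho')^{p\kappa}[\zeta]_{\rho'}.
\]
We may cut off $K$ outside $B_{1/2}$. Decomposing it over dyadic $\rho'\le1$ and using \eqref{eq:pair2}, we obtain
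\[
[\mathcal S(\chi_rG_H)]^*_\rho\lesssim\delta\sum_{\rho'\le\rho}(\rho')^{-a}\Big(\frac{\rho'}\rho\Big)^{m_+}+\delta\sum_{\rho<\rho'\le1}(\rho')^{-a}\Big(\frac{\rho'}\rho\Big)^{m_-}\lesssim\delta\rho^{-m_-}.
\]
By \eqref{eq:hyp} and \eqref{eq:exponents}, $\delta\rho^{-m_-}\le\eps r^\gamma(r/\rho)^{m_-}$. Together with Step 1 and \eqref{eq:schauder}, this gives for $\rho\ge8r$
\begin{equation}\label{eq:outer}
[e]^*_\rho\lesssim\eps r^\gamma(r/\rho)^{m_-}+X(r/\rho)^{m_+},\qquad[e]_\rho\lesssim\eps\rho^\gamma+X(r/\rho)^{m_+}.
\end{equation}

\textbf{Step 3: the degenerate region.} Let $M\ge32$ and $\varrho=Mr\le1/2$, and put $u=u_{s,z}$ and $w=u-P_z$. By \eqref{eq:outer} and Lemma \ref{lem:approx},
\[
[w]_\varrho\lesssim X_M:=\eps\varrho^\gamma+M^{-m_+}X.
\]
Test the difference of the equations for $u$ and $P_z$ with $(1-\chi_\varrho)(w-c)$, where $c$ is the mean of $w$ on $D_\varrho$. The term containing $\nabla\chi_\varrho$ is $O(\varrho^\sigma X_M^2)$. For the remaining terms we use \eqref{eq:As} and the elementary inequalities
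\begin{gather*}
(J(A,\xi')-J(A,\xi))\cdot(\xi'-\xi)\gtrsim(|\xi|+|\xi'|)^{p-2}|\xi'-\xi|^2,\\
t|\xi|^{p-1}|\xi'-\xi|\le\lambda(|\xi|+|\xi'|)^{p-2}|\xi'-\xi|^2+C_\lambda t^2|\xi|^p\qquad(0\le t\le1,\ \lambda>0).
\end{gather*}
This yields
\begin{equation}\label{eq:caccioppoli}
\int_{B_\varrho}(|\nabla u|+|\nabla P_z|)^{p-2}|\nabla w|^2\lesssim\varrho^\sigma X_M^2.
\end{equation}
On $\{r/4\le|y|\le32r\}$ the weight is comparable to $r^{(p-2)\kappa}$. Hence \eqref{eq:schauder} gives
\[
\sup_{r\le\rho\le8r}[e]_\rho\lesssim M^{\sigma/2}X_M=M^{\sigma/2+\gamma}\eps r^\gamma+M^{\sigma/2-m_+}X,
\]
with a constant independent of $M$. Since $m_+>\sigma/2$, we can fix $M$ so large that the last term is absorbed. We set $r_*=1/(2M)$. Then $X\lesssim\eps r^\gamma$, and \eqref{eq:e} follows from the last display and \eqref{eq:outer}.

Finally, \eqref{eq:caccioppoli} now shows that $r^{-\kappa}\nabla w(r\,\cdot)$ is $o(1)$ in $L^p(B_{32})$. By \ref{R1} it is bounded in $C^{0,\alpha_0}(B_{16})$. Interpolation gives \eqref{eq:core}.
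\end{proof}

\subsection{Differences of high order}

Fix an integer $N>\sigma$ and put $m_*=m_++\gamma<\sigma$. Let $|h|\le c_1r/N$. For fixed $s$ and $0\le l\le N$ write
\[
u_l=u_{s,lh},\qquad P_l=P(\cdot+lh),\qquad w_l=u_l-P_l.
\]
In the rest of this section $\Delta$ is the forward difference in $l$. Estimates are understood for all $l$ for which the differences are defined.

\begin{proposition}\label{prop:diff}
For $0\le j\le N$ and $r\le\rho\le1$ we have
\begin{equation}\label{eq:diff}
[\Delta^jw]_\rho\lesssim\eps\rho^\gamma(r/\rho)^{\min(j,m_*)}.
\end{equation}
\end{proposition}

\begin{proof}
The case $j=0$ follows from \eqref{eq:e} and Lemma \ref{lem:approx}. It implies \eqref{eq:diff} for all $j$ when $\rho\le4r$. Let $j\ge1$, and assume \eqref{eq:diff} for all smaller orders.

The fields $F_l=J(A_s,\nabla u_l)-J(I,\nabla P_l)$ are balanced. On $\{|y|\ge r/2\}$ we have
\begin{equation}\label{eq:DF}
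\Delta F=\cB\,\nabla\Delta w+(\cB-\cB^0)\nabla\Delta P,\qquad\cB_l=\int_0^1J_\xi(A_s,\nabla u_l+t\nabla\Delta u_l)\,dt,
\end{equation}
where $\cB^0$ is defined in the same way from $I$ and $P_l$. For small $c_1$ and $\eps$, each $\cB_l$ satisfies \eqref{eq:close} for $\rho\ge r$.

Put $t_i=(r/\rho)^{\min(i,m_*)}$, so that $t_it_{i'}\le t_{i+i'}$. By the discrete Leibniz rule, bounds of the form $\|\Delta^ig\|_\rho\lesssim t_i$, $0\le i\le i_0$, are preserved under products. They are also preserved under composition with a smooth function $\Psi$. This follows by induction from $\Delta\Psi(g)=\int_0^1\Psi'(g+t\Delta g)\,dt\,\Delta g$. In our case all gradients stay close to $\nabla P(y)\ne0$, where $J$ is smooth, and $[\Delta^iP]_\rho\lesssim t_i$. Moreover, $\cB_l-\cB_l^0$ is a linear expression in $A_s-I$, $\nabla w_l$ and $\nabla w_{l+1}$ whose coefficients are such compositions. The induction hypothesis therefore gives
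\[
\|\Delta^i\cB\|_\rho\lesssim\rho^{(p-2)\kappa}t_i,\qquad\|\Delta^i(\cB-\cB^0)\|_\rho\lesssim\eps\rho^{(p-2)\kappa+\gamma}t_i\qquad(0\le i<j).
\]
Applying $\Delta^{j-1}$ to \eqref{eq:DF}, we find that
\begin{equation}\label{eq:Dj}
\cB\nabla\Delta^jw-G_j\ \text{ is balanced},\qquad\langle G_j\rangle_\rho\lesssim\eps\rho^\gamma t_j.
\end{equation}

Suppose that $j=1$. Then $\Delta w=h\cdot v_1+\Delta e$, where $\Delta e$ vanishes on $\partial B$. Lemma \ref{lem:approx} and \eqref{eq:e} give $[h\cdot v_1]_\rho+[\Delta e]^*_\rho\lesssim\eps\rho^\gamma t_1$. We obtain \eqref{eq:diff} by applying \eqref{eq:schauder} to $\Delta e$, with source $G_1-\cB\nabla(h\cdot v_1)$.

Suppose that $j\ge2$. On $\partial B$ the function $w_l=v_0+lh\cdot v_1$ is affine in $l$, so $\Delta^jw$ vanishes there. The bound in \eqref{eq:Dj} equals $\eps r^\gamma(r/\rho)^m$ with $m=\min(j-\gamma,m_+)\in[m_-,m_+]$. Since $[\Delta^jw]_r\lesssim\eps r^\gamma$, Lemma \ref{lem:cut} and Proposition \ref{prop:weighted} give \eqref{eq:diff} for $\rho\ge4r$.
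\end{proof}

\subsection{Expansion of the energy}

For a function $g$ on $\R^n$ let $\Delta_hg=g(\cdot+h)-g$. The energies in the next statement are taken on $B$.

\begin{proposition}\label{prop:probe}
Assume \eqref{eq:hyp}, and let $|E_{A_0+H}(f)-E_{A_0}(f)|\le\tau E_{A_0}(f)$ for all $f$. Then, for $|h|\le c_1r/N$,
\[
\Big|\int H:\Delta_h^NT_I\Big|\le o(1)\,\delta r^{\sigma-a}+C\tau.
\]
\end{proposition}

\begin{proof}
Apply \eqref{eq:envelope} to $f=U_{lh}|_{\partial B}$ and take the $N$th difference in $l$. These boundary values have bounded energy. So it suffices to prove, uniformly in $s$, that
\[
\Big|\int H:K\Big|\le o(1)\,\delta r^{\sigma-a},\qquad K=\Delta^N\big(T(A_s,\nabla u_l)-T(I,\nabla P_l)\big)\big|_{l=0}.
\]
Proposition \ref{prop:diff} and the product rules in its proof give $\|K\|_\rho\lesssim\eps\rho^{p\kappa+\gamma}(r/\rho)^{m_*}$ for $\rho\ge r$. By \eqref{eq:pair2} and \eqref{eq:exponents}, summing over dyadic $\rho$,
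\[
\Big|\int H:\chi_rK\Big|\lesssim\eps\delta r^{m_*}\sum_{\rho\le1}\rho^{m_--a}\lesssim\eps\delta r^{\sigma-m_-+\gamma}\le\eps\delta r^{\sigma-a}.
\]

Let $K_0=(1-\chi_r)K$. By \eqref{eq:core} and \eqref{eq:As}, $\|K_0\|_{L^1}\le o(1)r^\sigma$. The tensor $T(A,\xi)$ is a locally Lipschitz function of $A$ and $|\xi|^{(p-2)/2}\xi$. Hence \ref{R3}, applied at scale $r$, gives $|K_0|_\alpha\lesssim r^{\sigma-\alpha}$. Using \eqref{eq:pair} with $\rho=\lambda r$, we obtain
\[
\Big|\int H:K_0\Big|\lesssim\delta r^{\sigma-a}\big(o(1)\lambda^{-a}+\lambda^{\alpha-a}\big)\qquad(0<\lambda\le1).
\]
It remains to let $\lambda$ tend to zero slowly with $\eps$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first prove an estimate for coefficients on $\R^n$. We then compare the boundary values of $A_1$ and $A_2$, which allows us to extend them beyond $\Omega$.

\subsection{Stability in the interior}

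\begin{proposition}\label{prop:interior}
There is $\eta>0$ with the following property. Let $A,H\colon\R^n\to\Sy$ satisfy $\supp H\subset B$ and $\|A-I\|_{C^{0,\alpha}}+\|H\|_{C^{0,\alpha}}\le\eta$. Suppose that
\begin{enumerate}[(i)]
\item $|E_{A+H}(f)-E_A(f)|\le\tau E_A(f)$ for all $f$, on every ellipsoid containing $\overline B$;
\item $\|\Pi_j\Div(J(A+H,e_i)-J(A,e_i))\|_{L^\infty}\le2^j\tau$ for all $i$ and all $j\geq1$.
\end{enumerate}
Then $\|H\|_{L^\infty}\lesssim\tau^{\alpha/(\sigma+\alpha)}$.
\end{proposition}

\begin{proof}
We may assume that $\delta=\|H\|_{-a}>0$. Define $\ell_0$ by $\delta=\eta^{1/2}\ell_0^{\alpha+a}$. As $\delta\lesssim\eta$, we have $\ell_0\le1$ for small $\eta$.

\textbf{Step 1: low and very high frequencies.} Because $\supp H\subset B$,
\begin{equation}\label{eq:low}
\delta\lesssim\sup_{j\ge1}2^{-ja}\|\Pi_jH\|_{L^\infty}.
\end{equation}
Indeed, suppose that $\|H_l\|_{-a}=1$ while the right side tends to zero. A subsequence converges weakly to a distribution $H_\infty$ supported in $\overline B$, and $\Pi_0H_l\to\Pi_0H_\infty$ uniformly. So $H_\infty\ne0$. But $H_\infty$ and its Fourier transform both have compact support, which is impossible.

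Let $j\ge1$ and $\ell=2^{-j}$. If $\ell\le\ell_0$, the H\"older bound gives
\begin{equation}\label{eq:high}
\ell^a\|\Pi_jH\|_{L^\infty}\lesssim\eta\ell^{\alpha+a}\le\eta^{1/2}\delta.
\end{equation}
In Steps 2 and 3 we assume that $\ell>\ell_0$.

\textbf{Step 2: inversion of the symbol.} For $R\in O(n)$ and $1\le i\le n$, put $K_{R,i}=\Delta_{e_i}^NT_R$. Since $N>\sigma$, this kernel belongs to $W^{1,1}(\R^n)$. Away from the origin its Fourier transform is $(e^{\mathrm i\omega_i}-1)^N\widehat T_R(\omega)$. Let
\[
M_{R,i}(x)=\ell^{-n}\int H(y):K_{R,i}\Big(\frac{y-x}\ell\Big)dy=\ell^{-\sigma}\int H(y):(\Delta^N_{\ell e_i}T_R)(y-x)\,dy.
\]
For $1/2\le|\omega|\le2$, the numbers $e^{\mathrm i\omega_i}-1$ do not all vanish. By Proposition \ref{prop:elliptic} and Lemma \ref{lem:algebra}(i), the map
\[
H'\mapsto\big((H':\widehat K_{R,i}(-\omega))_{R,i},\ (\omega\cdot\Gamma_iH')_i\big)
\]
is therefore injective on complex symmetric matrices. By compactness, a fixed finite set of rotations suffices for all these $\omega$. The resulting matrix has a smooth left inverse. Hence
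\begin{equation}\label{eq:inversion}
\|\Pi_jH\|_{L^\infty}\lesssim\max_{R,i}\|M_{R,i}\|_{L^\infty}+\ell\max_i\|\Pi_j\Div(\Gamma_iH)\|_{L^\infty}.
\end{equation}
We can write $J(A+H,e_i)-J(A,e_i)=\Gamma_iH+\Xi_iH$ with $\|\Xi_i\|_{C^{0,\alpha}}\lesssim\eta$. By (ii) and \eqref{eq:pair}, the last term in \eqref{eq:inversion} is $O(\tau+\eta\delta\ell^{-a})$.

\textbf{Step 3: the estimate of $M_{R,i}$.} Let $L$ be large. If $|x|\ge L$, the kernel defining $M_{R,i}(x)$ has $C^1(B_2)$ norm $O(\ell^{N-\sigma}L^{p\kappa-N})$. Thus $|M_{R,i}(x)|\lesssim L^{-n}\delta$.

Let $|x|\le L$, and put $Q=A(x)^{1/2}R$. We change variables by $y=x+4LQ\tilde y$ and set
\[
A_0(\tilde y)=Q^{-1}A(y)Q^{-T},\qquad\widetilde H(\tilde y)=Q^{-1}H(y)Q^{-T},\qquad h=\frac{\ell R^{-1}e_i}{4L},\qquad r=\frac{N|h|}{c_1}.
\]
For large $L$ and small $\eta$, the ball $\{|\tilde y|<1/2\}$ corresponds to an ellipsoid containing $\overline B$, and $r\le r_*$. Also $A_0(0)=I$, and
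\[
\|\widetilde H\|_{-a}\le C_L\delta\le C_L\eta^{1/2}\ell^{\alpha+a}.
\]
So \eqref{eq:hyp} holds for $A_0,\widetilde H$ with $\eps=C_L'\eta^{1/2}$. By (i), Proposition \ref{prop:probe} applies. In the original variables it states that
\[
\Big|\ell^{-n}\int H(y):K^S\Big(\frac{y-x}\ell\Big)dy\Big|\le o_L(1)\delta\ell^{-a}+C_L\tau\ell^{-\sigma}.
\]
Here $S=A(x)^{-1/2}$, $K^S(y)=SK_{R,i}(Sy)S$, and $o_L(1)\to0$ as $\eta\to0$ for fixed $L$. As $S\to I$, we have $K^S\to K_{R,i}$ in $W^{1,1}$. By \eqref{eq:pair} we may thus replace $K^S$ by $K_{R,i}$ in this estimate.

\textbf{Step 4: absorption.} Combining \eqref{eq:low}, \eqref{eq:high}, \eqref{eq:inversion} and Step 3, we get
\[
\delta\le\big(CL^{-n}+o_L(1)\big)\delta+C_L\tau\ell_0^{a-\sigma},
\]
where $C$ is independent of $L$. We fix first $L$ and then $\eta$ so that the bracket is at most $1/2$. It follows that $\ell_0^{\sigma+\alpha}\lesssim\tau$. Finally, \eqref{eq:interp} with $\rho=\ell_0$ gives $\|H\|_{L^\infty}\lesssim\ell_0^\alpha$.
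\end{proof}

\subsection{Stability at the boundary}

The first step below adapts the argument of Salo and Zhong \cite{SZ} to matrix coefficients.

\begin{lemma}\label{lem:boundary}
Let $\|A_j-I\|_{C^{0,\alpha}(\overline\Omega)}$ be small, and let $\Div J(A_j,e_i)=0$ in $\Omega$ for $j=1,2$ and all $i$. Put $\tau=\dist(\Lambda_{A_1},\Lambda_{A_2})$. Then $\|A_1-A_2\|_{L^\infty(\partial\Omega)}\lesssim\tau^c$ for some constant $c\in(0,1)$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Fix $x_0\in\partial\Omega$ and a unit vector $\theta\perp\nu=\nu(x_0)$. For a positive definite matrix $K$ put
\[
q_\theta(K)=(K\nu\cdot\nu)^{1/2}\Big(K\theta\cdot\theta-\frac{(K\theta\cdot\nu)^2}{K\nu\cdot\nu}\Big)^{(p-1)/2}.
\]
We claim that
\begin{equation}\label{eq:q}
|q_\theta(A_1(x_0))-q_\theta(A_2(x_0))|\lesssim\tau.
\end{equation}
Flatten the boundary by a smooth map whose derivative at $x_0$ is orthogonal. We may then assume that $x_0=0$ and that $\Omega=\{x_n>0\}$ near $0$. Let $K=A_j(0)$. Choose $\zeta\in\theta+\R e_n$ with $K\zeta\cdot e_n=0$, and put $\lambda=(K\zeta\cdot\zeta/K_{nn})^{1/2}$.

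There is a nonconstant smooth periodic function $w$ such that $e^{-x_2}w(x_1)$ is $p$-harmonic in the plane; see \cite{Wo} and \cite[Lemma 3.1]{SZ}. Consequently $W=e^{-\lambda x_n/\ell^2}w(\zeta\cdot x/\ell^2)$ solves $\Div J(K,\nabla W)=0$. Let $\phi\ge0$ be a smooth cutoff with $\phi(0)=1$ and $\phi^{p-1}$ Lipschitz. Put $\phi_\ell=\phi(\cdot/\ell)$, $v=\phi_\ell W$ and $\mathcal E=\ell^{n+1-2p}$. The trace $f$ of $v$ does not depend on $j$. Integrating in $x_n$ and averaging over the period, we find as $\ell\to0$
\begin{equation}\label{eq:wolff}
\mathcal E^{-1}\int_\Omega(A_j\nabla v\cdot\nabla v)^{p/2}\to c_*\lambda^{-1}(K\zeta\cdot\zeta)^{p/2}=c_*q_\theta(K),
\end{equation}
where $c_*>0$ depends only on $\phi$, $w$ and $p$.

The field $J(A_j,\nabla v)$ differs from $\phi_\ell^{p-1}J(K,\nabla W)$ by $o(\mathcal E^{1/p'})$ in $L^{p'}$, where $p'=p/(p-1)$. The divergence of the latter field, multiplied by $x_n$, is $O(\ell\mathcal E^{1/p'})$ in $L^{p'}$. Let $u$ be the solution with trace $f$. Convexity and Hardy's inequality give
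\[
0\le\int_\Omega(A_j\nabla v\cdot\nabla v)^{p/2}-E_{A_j}(f)\le p\int_\Omega J(A_j,\nabla v)\cdot\nabla(v-u)=o(\mathcal E).
\]
So $\mathcal E^{-1}E_{A_j}(f)$ has the limit in \eqref{eq:wolff}, and \eqref{eq:q} follows.

\textbf{Step 2.} Let $\|g\|_{C^1(\overline\Omega)}\le1$ and $0<t\le1/2$. We use convexity for $A_1$ and the competitor $x_i+tg$ for $A_2$. This gives
\[
pt\langle\Lambda_{A_1}x_i,g\rangle\le E_{A_1}(x_i+tg)-E_{A_1}(x_i)\le pt\langle\Lambda_{A_2}x_i,g\rangle+C(t^2+\tau).
\]
Optimizing in $t$ and changing the sign of $g$, we obtain
\[
\Big|\int_{\partial\Omega}g\,\big(J(A_1,e_i)-J(A_2,e_i)\big)\cdot\nu\,dS\Big|\lesssim\tau^{1/2}.
\]
The function $(J(A_1,e_i)-J(A_2,e_i))\cdot\nu$ is bounded in $C^{0,\alpha}(\partial\Omega)$. By interpolation it is uniformly $O(\tau^c)$ for some $c\in(0,1)$.

\textbf{Step 3.} Consider the map $K\mapsto\big((q_\theta(K))_\theta,(J(K,e_i)\cdot\nu)_i\big)$. Its derivative at $I$ in the direction $H$ has the components $\frac12(H\nu\cdot\nu+(p-1)H\theta\cdot\theta)$ and $\nu\cdot\Gamma_iH$. By Lemma \ref{lem:algebra} this derivative is injective. So the map is bi-Lipschitz near $I$, uniformly in $\nu$. The lemma follows from Steps 1 and 2.
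\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a dilation we may assume that $\overline\Omega\subset B_{1/2}$. Let $\Phi_j$ be given by Lemma \ref{lem:coord}, and put $A_j'=(\Phi_j)_*A_j$. This does not change the DN maps. Let $\tau_1=\dist(\Lambda_{A_1},\Lambda_{A_2})^c$ with $c$ from Lemma \ref{lem:boundary}. We have $\tau_1\le1$ for small $\eps_0$.

Extend $A_1'$ to a coefficient $A$ on $\R^n$ with $\|A-I\|_{C^{0,\alpha}}\lesssim\eps_0$. Put $H=A_2'-A_1'$ on $\overline\Omega$. Outside $\Omega$, take a H\"older extension of each entry of $H|_{\partial\Omega}$, truncate it at the level $\|H\|_{L^\infty(\partial\Omega)}$, and multiply by a cutoff supported in $B$ and equal to $1$ on $B_{1/2}$. By Lemma \ref{lem:boundary},
\[
\|H\|_{C^{0,\alpha}(\R^n)}\lesssim\eps_0,\qquad|H|\lesssim\tau_1\ \text{ on }\R^n\setminus\Omega.
\]

We verify the hypotheses of Proposition \ref{prop:interior} with $\tau=C\tau_1$. The energy of $A$ on an ellipsoid $O\supset\overline B$ is the minimum of
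\[
\int_{O\setminus\Omega}(A\nabla u\cdot\nabla u)^{p/2}\,dx+E_{A_1'}(u|_{\partial\Omega})
\]
over all $u$ with the prescribed values on $\partial O$. When $A$ is replaced by $A+H$, each term changes by a factor $1+O(\tau_1)$. This proves (i).

The field $G=J(A+H,e_i)-J(A,e_i)$ is continuous, divergence free in $\Omega$, and $O(\tau_1)$ outside $\Omega$. Therefore
\[
\Div G=\Div(\mathbf 1_{\R^n\setminus\Omega}G)-(G\cdot\nu)\,dS_{\partial\Omega}.
\]
Applying $\Pi_j$ to either term gives a function of size $O(2^j\tau_1)$. This proves (ii).

For small $\eps_0$ we conclude that $\|A_2'-A_1'\|_{L^\infty(\Omega)}\lesssim\tau_1^{\alpha/(\sigma+\alpha)}$. Set $\Phi=\Phi_2^{-1}\circ\Phi_1$. Then
\[
A_2-\Phi_*A_1=(\Phi_2^{-1})_*(A_2'-A_1'),
\]
and the theorem follows with $\vartheta=c\alpha/(\sigma+\alpha)$.
\end{proof}

\begin{thebibliography}{QXZZ26}

\bibitem[CF24]{CF} C.~I. C\^arstea and A.~Feizmohammadi, \emph{Two uniqueness results in the inverse boundary value problem for the weighted $p$-Laplace equation}, arXiv:2405.04123.

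\bibitem[CKM26]{CKM} C.~I. C\^arstea, M.~Kar and S.~Mishra, \emph{The inverse boundary value problem for the $p$-Laplacian on bordered surfaces of arbitrary genus}, arXiv:2612.26874.

\bibitem[DKN20]{DKN} T.~Daud\'e, N.~Kamran and F.~Nicoleau, \emph{On nonuniqueness for the anisotropic Calder\'on problem with partial data}, Forum Math. Sigma 8 (2020), e7.

\bibitem[DE08]{DE} L.~Diening and F.~Ettwein, \emph{Fractional estimates for non-differentiable elliptic systems with general growth}, Forum Math. 20 (2008), 523--556.

\bibitem[Gal11]{Gal} G.~P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.

\bibitem[GG84]{GG} M.~Giaquinta and E.~Giusti, \emph{Global $C^{1,\alpha}$-regularity for second order quasilinear elliptic equations in divergence form}, J. Reine Angew. Math. 351 (1984), 55--65.

\bibitem[GT01]{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

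\bibitem[GKS16]{GKS} C.-Y. Guo, M.~Kar and M.~Salo, \emph{Inverse problems for $p$-Laplace type equations under monotonicity assumptions}, Rend. Istit. Mat. Univ. Trieste 48 (2016), 79--99.

\bibitem[JLS17]{JLS} V.~Julin, T.~Liimatainen and M.~Salo, \emph{$p$-harmonic coordinates for H\"older metrics and applications}, Comm. Anal. Geom. 25 (2017), 395--430.

\bibitem[KS26]{KS} E.~Kauranen and J.~Siltakoski, \emph{Entire $p$-harmonic functions with an isolated critical point and failure of $C^1$-regularity of the natural gradient}, arXiv:2609.29122.

\bibitem[Kon67]{Ko} V.~A. Kondrat'ev, \emph{Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. 16 (1967), 209--292.

\bibitem[Kro73]{Kr} I.~N. Krol', \emph{The behavior of the solutions of a certain quasilinear equation near zero cusps of the boundary}, Trudy Mat. Inst. Steklov. 125 (1973), 140--146.

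\bibitem[LU89]{LU} J.~M. Lee and G.~Uhlmann, \emph{Determining anisotropic real-analytic conductivities by boundary measurements}, Comm. Pure Appl. Math. 42 (1989), 1097--1112.

\bibitem[Lie88]{Lie} G.~M. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. 12 (1988), 1203--1219.

\bibitem[LL26]{LL} C.-L. Lin and Y.-H. Lin, \emph{A rigidity result for the weighted $p$-Laplace equation in higher dimensions}, arXiv:2610.05866.

\bibitem[Lin26]{Lin} Y.-H. Lin, \emph{The anisotropic Calder\'on problem: rigidity near the Euclidean metric}, arXiv:2609.17261.

\bibitem[Man01]{Man} N.~Mandache, \emph{Exponential instability in an inverse problem for the Schr\"odinger equation}, Inverse Problems 17 (2001), 1435--1444.

\bibitem[Man88]{Mf} J.~J. Manfredi, \emph{Regularity for minima of functionals with $p$-growth}, J. Differential Equations 76 (1988), 203--212.

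\bibitem[MP78]{MP} V.~G. Maz'ya and B.~A. Plamenevski\u\i, \emph{Estimates in $L_p$ and in H\"older classes, and the Miranda--Agmon maximum principle for the solutions of elliptic boundary value problems in domains with singular points on the boundary}, Math. Nachr. 81 (1978), 25--82.

\bibitem[MS26]{MS} S.~Mu\~noz-Thon and P.~Stefanov, \emph{Local rigidity of conformally Euclidean metrics for the anisotropic Calder\'on problem}, arXiv:2609.13400.

\bibitem[Ope26]{OAI} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[PT26]{PT} D.~M. Pellegrino and E.~V. Teixeira, \emph{Runge approximation for the $p$-Laplace equation}, arXiv:2612.35857.

\bibitem[QXZZ26]{QXZZ} D.~Qiu, X.~Xu, Y.~Zhao and T.~Zhou, \emph{On an inverse boundary value problem for the weighted $p$-Laplace equation}, arXiv:2612.07881.

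\bibitem[SZ12]{SZ} M.~Salo and X.~Zhong, \emph{An inverse problem for the $p$-Laplacian: boundary determination}, SIAM J. Math. Anal. 44 (2012), 2474--2495.

\bibitem[Sim97]{Si} L.~Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997), 391--407.

\bibitem[SU91]{SU} J.~Sylvester and G.~Uhlmann, \emph{Inverse problems in anisotropic media}, Contemp. Math. 122 (1991), 105--117.

\bibitem[Wol07]{Wo} T.~H. Wolff, \emph{Gap series constructions for the $p$-Laplacian}, J. Anal. Math. 102 (2007), 371--394.

\end{thebibliography}

\end{document}
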